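\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newenvironment{proof}{{\bf Proof}:\quad}{\hfill$\Box$\par\vspace*{0.4cm}}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\WW}{{\bf W}}
\newcommand{\LL}{{\bf L}}
\newcommand{\TT}{{\bf T}}
\newcommand{\GG}{{\bf G}}
\newcommand{\un}{{\bf 1}}
\renewcommand{\H}{{\rm H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\Chow}{{\rm Chow}}
\newcommand{\Num}{{\rm Num}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Picn}{{\rm Pic}^{\rm num}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\crys}{{\rm crys}}
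\newcommand{\DR}{{\rm DR}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\LAlb}{LAlb}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title{\bf Numerical Picard 1-motives and\\ the last case of Deligne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the remaining case of Deligne's conjecture on 1-motives: the largest
torsion-free quotient of $\H^n(X,\ZZ)$ with Hodge types in $\{n-1,n\}^2$ has a
purely algebraic construction, also for $n<\dim X$. The construction uses
weight complexes modulo numerical equivalence, and it gives the two known
cases as well.

We then turn to the crystalline analogue proposed by Andreatta and
Barbieri Viale. We show that its integral form fails for the saturated weight
filtration, and that its form up to isogeny implies that numerical and
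homological equivalence agree for one-cycles.
\end{abstract}

\section*{}

Deligne's theory of 1-motives \cite[\S 10]{De} makes a part of mixed Hodge
theory algebraic. Call a graded-polarizable mixed Hodge structure
{\em 1-motivic} if its types lie in $\{-1,0\}^2$. The torsion-free ones are
exactly the Hodge realizations of complex 1-motives.

Let $X$ be a complex variety of dimension $\leq d$. The Hodge types of
$\H^n(X)$ lie in the square $[0,m]^2$, where $m=\min(n,d)$, and two opposite
corners of this square produce 1-motives. Let ${\rm I}(\H^n)$ be the largest
1-motivic substructure of $\H^n(X,\ZZ(1))/{\rm torsion}$, and let
${\rm II}_m(\H^n)$ be the largest torsion-free 1-motivic quotient of
$\H^n(X,\ZZ(m))$. Deligne conjectured \cite[10.4.1]{De} that the 1-motives
$${\rm I}(\H^n),\qquad {\rm II}_n(\H^n)\ \ (n\leq d),\qquad
{\rm II}_d(\H^n)\ \ (n\geq d)$$
can be defined purely algebraically, together with the maps relating their
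$\ell$-adic and De Rham realizations to the cohomology of $X$. He treated
curves. The known general results are the following.\\

\noindent{\bf Theorem A} (\cite{BRS}, \cite{Ra}, \cite{BK}):\ The conjecture
holds up to isogeny for ${\rm I}(\H^n)$, and for ${\rm II}_d(\H^n)$ with
$n\geq d$.\\

Ramachandran \cite{Ra} also explains how \'etale cohomology removes the
isogeny. In positive characteristic, Andreatta and Barbieri Viale studied the
crystalline realization $\TT_\crys$ of 1-motives and settled degree one.\\

\noindent{\bf Theorem B} (\cite{AB}):\ For a variety $X$ over a perfect field
$k$ of characteristic $p\geq3$ there is a functorial isomorphism
$\TT_\crys(\Pic^+(X))\cong\H^1_\crys(X/\WW(k))(1)$.\\

Their Conjecture~C is the crystalline form of case~I. It predicts that a
1-motive $\Pic^+(X,Y;i)$, built as in \cite{BRS}, realizes the part of
$\H^{i+1}_\crys((X,Y)/\WW(k))$ formed by the classes of weight $\leq1$ and the
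divisor classes of weight $2$, possibly only up to isogeny.

The case ${\rm II}_n$ with $n<d$ is left open in \cite[Introduction]{BK}. The
difficulty is already visible when $X$ is the complement of a strict normal
crossing divisor in a smooth projective variety. Let $D^{(b)}$ be the disjoint
union of the $b$-fold intersections of its components. The pieces of weights
$2n-1$ and $2n-2$ of $\H^n(X)$ involve the kernels of the Gysin maps
$$\H^1(D^{(n-1)})\to\H^3(D^{(n-2)}),\qquad
\H^2(D^{(n-2)})\to\H^4(D^{(n-3)}).$$
For $n<d$ the targets belong to cycles of codimension two on varieties of
arbitrary dimension. No Picard or Albanese functor sees them.

\subsection*{The results}
We attach to every geometric motive $M$, in the sense of Voevodsky, its
{\em numerical Picard 1-motive} $\Picn(M)$. One takes all morphisms from
1-motives to $M$, divides each source by its numerically trivial part, and
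passes to the limit (Section~1). The definition involves algebraic cycles
only. A priori the result is an ind-object of the category of 1-motives up to
isogeny.

Write $\TT$ for the rational Hodge realization of 1-motives, $\H_0(M)$ for the
Hodge realization of $M$ in degree $0$, and $H_{(1)}$ for the largest 1-motivic
substructure of a mixed Hodge structure $H$.\\

\noindent{\bf Theorem A${}^\prime$}:\ {\em Let $k\subset\CC$ be algebraically
closed, let $X$ be a $k$-variety of dimension $\leq d$, let $Y\subset X$ be
closed, and let $n\geq0$. Let $M$ be one of the motives
$$M(X,Y)^*(1)[n],\qquad M(X,Y)(1-n)[-n],\qquad M(X,Y)(1-d)[-n].$$
Then $\Picn(M)$ is a 1-motive up to isogeny, and there is a functorial
isomorphism of mixed Hodge structures
$$\TT(\Picn(M))\cong\H_0(M)_{(1)}.$$}

The first motive gives ${\rm I}(\H^n)$. The other two give the Cartier duals
of ${\rm II}_n(\H^n)$ and ${\rm II}_d(\H^n)$. The new case is the second one.\\

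\noindent{\bf Corollary}:\ {\em Deligne's conjecture holds in all three cases,
without isogeny and for relative cohomology. In particular, for every $n$
there is an algebraically defined 1-motive ${\bf II}^n(X,Y)$ over $k$,
contravariant in $(X,Y)$, with Hodge realization ${\rm II}_n(\H^n(X,Y))$. It
comes with algebraically defined surjections
$$\H^n_{\et}(X,Y;\ZZ_\ell(n))\to\TT_\ell({\bf II}^n(X,Y)),\qquad
\H^n_\DR(X,Y)(n)\to\TT_\DR({\bf II}^n(X,Y)),$$
compatible with the comparison isomorphisms. If $(X,Y)$ is defined over a
subfield with algebraic closure $k$, so is ${\bf II}^n(X,Y)$.}\\

The proof has two steps. In Section~2 we show that a morphism from a 1-motive
to $M$ is numerically trivial exactly when its Hodge realization vanishes. The
terms of the weight complex of a variety are divisible by prescribed powers of
the Lefschetz motive. This confines all cycles in the argument to codimension
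at most two, where theorems of Lefschetz and Lieberman apply. In Section~3 we
produce enough morphisms from 1-motives, by applying the main theorem of
Barbieri-Viale and Kahn \cite{BK} to an $n$-skeleton of $X$. The use of
intersection theory to define higher Picard varieties goes back to the smooth
projective case; see \cite{Li2}.

The integral structure in the Corollary is taken from \'etale cohomology, as
in \cite{Ra}. Barbieri-Viale, Rosenschon and Saito left open whether their own
1-motive already has the right lattice \cite[Introduction]{BRS}. We show in
Section~4 that it does not. At the prime $p$ the situation is worse.\\

\noindent{\bf Theorem B${}^\prime$}:\ {\em Let $k$ be algebraically closed of
characteristic $p>0$.
\begin{itemize}
\item[\rm 1)] There are a smooth projective surface $X$ and a smooth curve
$Y\subset X$ such that $H=\H^2_\crys((X,Y)/\WW(k))$ is free and
$H\cap W_1(H\otimes\QQ)$ is not stable under $V=pF^{-1}$. This lattice is
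therefore not the crystalline realization of any 1-motive.
\item[\rm 2)] Let $X$ be smooth and projective. Suppose that Conjecture~C holds
up to isogeny for $i=2$ and all curves $Y\subset X$. Then every numerically
trivial one-cycle on $X$ has zero class in rational crystalline cohomology.
\end{itemize}}

Part 1) shows that the integral statement of Theorem~B does not extend to
degree two when weights are defined on the lattice as in Deligne's conjecture.
The proof of Theorem~B${}^\prime$ is in Section~5.

\subsection*{Open problems}
We neither prove nor disprove Conjecture~C up to isogeny. By
Theorem~B${}^\prime$, a proof would establish the standard conjecture $D$ for
one-cycles in characteristic $p$.

The definition of $\Picn$ makes sense in characteristic $p$, but our proof of
Theorem~A${}^\prime$ does not apply there. We do not know whether
$\Picn(M(X)(1-n)[-n])$ is then always a 1-motive.

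\subsection*{Notation}
The field $k$ is algebraically closed. A variety is a separated $k$-scheme of
finite type. We write $\cM$ for the category of 1-motives over $k$ up to
isogeny. It is abelian and its objects have finite length.

We write $\DM$ for Voevodsky's category of geometric motives with rational
coefficients \cite{Voe}, $M^*$ for the dual of $M$, and $M(X,Y)$ for the cone
of $M(Y)\to M(X)$. Put $\un=\QQ(0)$ and $\LL=\QQ(1)[2]$. Chow motives form a
full subcategory $\Chow\subset\DM$. For $Z$ and $Z'$ smooth and projective,
with $Z'$ equidimensional,
\begin{equation}\label{hom}
\Hom(M(Z),M(Z')\otimes\LL^r)=\CH^{\dim Z'+r}(Z\times Z')_\QQ .
\end{equation}
A Chow motive is effective if it is a direct summand of some $M(Z)$. Numerical
equivalence is denoted by $\equiv$. The category $\Num$ of pure motives modulo
$\equiv$ is abelian and semisimple \cite{Ja}.

\section{The numerical Picard 1-motive}
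In this section the characteristic of $k$ is arbitrary.

\subsection{1-motives as geometric motives}\label{tot}
By Voevodsky and Orgogozo \cite{Or} there is a fully faithful triangulated
functor $\Tot\colon{\rm D}^b(\cM)\to\DM$. Its image is the thick subcategory
generated by the motives of smooth projective curves, so it is stable under
$M\mapsto M^*(1)$. The category $\cM$ has homological dimension $\leq1$
\cite{Or}. Hence every object of ${\rm D}^b(\cM)$ is the sum of its shifted
cohomology objects.

We omit $\Tot$ from the notation and normalize it as in \cite{BK}:
$$[\ZZ\to0]=\un,\qquad[0\to A]=h_1(A)[-1],\qquad[0\to\GG_m]=\LL[-2].$$
Here $A$ is an abelian variety, and the Chow motive $h_1(A)$ is a direct
summand of the motive of a smooth projective curve.

\subsection{Weight complexes}\label{wc}
Bondarko's weight complex is a triangulated functor
$t\colon\DM\to{\rm K}^b(\Chow)$ which is the identity on $\Chow$ and commutes
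with Tate twists \cite{Bo1,Bo2,Bo3}. We number it homologically, with
differentials $\partial\colon t_{j+1}(M)\to t_j(M)$. Let $\nu_j(M)$ be the
$j$-th homology object of the image of $t(M)$ in ${\rm K}^b(\Num)$. Then
$\nu_*$ is a homological functor on $\DM$.

Let $N$ be a 1-motive with lattice of rank $r$, abelian part $A$ and torus of
dimension $s$. Its weight filtration shows that $t(N)$ is a complex
\begin{equation}\label{P}
P_0\to P_{-1}\to P_{-2},\qquad
P_0=\un^{\oplus r},\quad P_{-1}=h_1(A),\quad P_{-2}=\LL^{\oplus s}.
\end{equation}
The $\ell$-adic homology of $P_j$ is concentrated in degree $-j$. So every
morphism between motives of two different types in \eqref{P} is homologically,
hence numerically, trivial. It follows that $\nu_j(N)$ is the image of $P_j$
in $\Num$. It also follows that the connecting maps of $\nu_*$ vanish on short
exact sequences in $\cM$. Thus {\em each $\nu_j$ is exact on $\cM$}.

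\subsection{The functor $\Picn$}
Let $M\in\DM$ and $N\in\cM$. Call $f\colon N\to M$ {\em numerically trivial}
if $\nu_j(f)=0$ for all $j$.

\begin{lemma}\label{kernel}
Every $f\colon N\to M$ has a largest subobject $K_f\subset N$ on which it is
numerically trivial. For $g\colon N'\to N$ in $\cM$ we have
$K_{fg}=g^{-1}(K_f)$.
\end{lemma}
\begin{proof}
Since $\nu_j$ is exact, a morphism is numerically trivial if and only if it
becomes so after precomposition with an epimorphism of $\cM$. Applying this to
$K\oplus K'\to K+K'$, we see that the subobjects on which $f$ is numerically
trivial are stable under sums. As $N$ has finite length, there is a largest
one. Applying it to $K\to g(K)$, for $K\subset N'$, we see that
$K\subset K_{fg}$ if and only if $g(K)\subset K_f$.
\end{proof}

Write $(N',f')\leq(N,f)$ if $f'=fg$ for some $g\colon N'\to N$. This preorder
is directed, because we can form direct sums. By Lemma~\ref{kernel}, $g$
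induces a monomorphism $N'/K_{f'}\to N/K_f$. This monomorphism does not depend
on $g$. Indeed, if $fg=fg'$ then $K_{f(g-g')}=N'$, so $g-g'$ maps $N'$
into $K_f$.

\begin{definition}
The {\em numerical Picard 1-motive} of $M$ is the ind-object
$$\Picn(M):=\varinjlim_{f\colon N\to M}N/K_f$$
of $\cM$.
\end{definition}

For $h\colon M\to M'$ we have $K_f\subset K_{hf}$, so $\Picn$ is a functor.

\section{Numerical and homological triviality}
In Sections~2 and~3 we assume $k\subset\CC$.

\subsection{Realizations}\label{real}
Huber's realization \cite{Hu} gives a homological functor $\H_*$ from $\DM$ to
graded-polarizable mixed $\QQ$-Hodge structures. It extends the singular
homology of varieties and commutes with twists and duals. It has $\ell$-adic
and De Rham companions, related to it by functorial comparison isomorphisms.

For a 1-motive $N$ we have $\H_q(N)=0$ for $q\neq0$, and $\H_0(N)$ is
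functorially isomorphic to Deligne's Hodge realization $\TT(N)$ \cite{Vol}.
For the $\ell$-adic and De Rham realizations of 1-motives in this setting we
follow \cite{BK}.

For $M\in\DM$ there is a spectral sequence of mixed Hodge structures
$$E^1_{j,q}=\H_q(t_j(M))\Longrightarrow\H_{j+q}(M),$$
functorial in $M$ from $E^2$ on \cite[\S2.3]{Bo2}. The term $E^1_{j,q}$ is pure
of weight $-q$. Hence the sequence degenerates at $E^2$ and gives a functorial
isomorphism
\begin{equation}\label{gr}
\Gr^W_j\H_0(M)\cong
\frac{{\rm Ker}\bigl(\H_{-j}(t_j(M))\to\H_{-j}(t_{j-1}(M))\bigr)}
{\im\bigl(\H_{-j}(t_{j+1}(M))\to\H_{-j}(t_j(M))\bigr)} .
\end{equation}

\subsection{Divisibility of weight complexes}

\begin{lemma}\label{div}
Let $M=M(X,Y)(1-n)[-n]$. Then $t(M)$ can be represented by a complex such that
$t_j(M)\otimes\LL^{j+1}$ is effective for every $j$.
\end{lemma}
\begin{proof}
Let $\cS$ be the class of motives whose weight complex can be represented by a
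complex $t_\bullet$ with $t_j\otimes\LL^j$ effective for every $j$. It contains
the motives of smooth projective varieties. It is stable under extensions,
under $M\mapsto M[1]$, and under $M\mapsto M(1)[1]=M\otimes\LL[-1]$.

Let $U$ be the complement of a strict normal crossing divisor in a smooth
projective variety. We show that $M(U)\in\cS$ by induction on the number of
smooth divisors that make up the boundary. Omitting one of them, we write
$U=U'-Z$ with $Z$ a smooth divisor in $U'$. The induction hypothesis applies
to $U'$ and to $Z$, and we conclude by the Gysin triangle
$$M(Z)(1)[1]\to M(U)\to M(U').$$

Now let $X$ be any variety, which we may take reduced. By Chow's lemma and
resolution of singularities there is a proper birational map $U\to X$ with $U$
as above. It is an isomorphism outside a closed subset $Z\subset X$ such that
$Z$ and its inverse image $E$ have smaller dimension. The blow-up triangle
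\cite[\S4.1]{Voe}
$$M(U)\oplus M(Z)\to M(X)\to M(E)[1]$$
and induction on the dimension give $M(X)\in\cS$. The triangle
$M(X)\to M(X,Y)\to M(Y)[1]$ then gives $M(X,Y)\in\cS$.

Finally $M=M(X,Y)\otimes\LL^{1-n}[n-2]$, so that
$$t_j(M)\otimes\LL^{j+1}=t_{j-n+2}(M(X,Y))\otimes\LL^{j-n+2}.$$
\end{proof}

\subsection{The comparison}
We use two classical facts about a smooth projective $k$-variety.
\begin{itemize}
\item[(L1)] Every rational Hodge class of degree two is the class of a
$\QQ$-divisor over $k$. This is Lefschetz's theorem, together with the
invariance of the N\'eron-Severi group under extension of algebraically closed
fields.
\item[(L2)] A numerically trivial cycle of codimension $\leq2$ has zero class
in rational cohomology \cite{Li1}.
\end{itemize}

\begin{proposition}\label{key}
Let $M\in\DM$. Assume one of the following conditions:
\begin{itemize}
\item[\rm a)] $t(M)$ is represented by a complex with $t_j(M)\otimes\LL^{j+1}$
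effective for every $j$;
\item[\rm b)] $M=E^*(1)$ for an effective geometric motive $E$.
\end{itemize}
Then a morphism $f\colon N\to M$ from a 1-motive is numerically trivial if and
only if $\H_0(f)=0$.
\end{proposition}
\begin{proof}
Represent $t(f)$ by a map of complexes with source \eqref{P}. Fix
$j\in\{0,-1,-2\}$. Put $P=P_j$ and $t_i=t_i(M)$, and write $\H$ for $\H_{-j}$.
We have morphisms of Chow motives
$$P\stackrel{\varphi}{\longrightarrow}t_j
\stackrel{\partial}{\longleftarrow}t_{j+1}.$$
Consider the two statements
\begin{itemize}
\item[(N)] $\varphi\equiv\partial\beta$ for some $\beta\colon P\to t_{j+1}$;
\item[(H)] $\im\H(\varphi)\subset\im\H(\partial)$.
\end{itemize}
Since $\Num$ is semisimple, (N) means that $\nu_j(f)=0$. By \eqref{gr}, (H)
means that $\Gr^W_j\H_0(f)=0$. A morphism of mixed Hodge structures vanishes if
and only if its graded pieces do. So it suffices to show that (N) and (H) are
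equivalent.

\smallskip
{\em Case} a). According as $j=0,-1,-2$, the motive $P\otimes\LL^{j+1}$ is
$\LL^{\oplus r}$, $h_1(A)$ or $\un^{\oplus s}$. In each case it is a summand of
$M(C)$ for a smooth projective curve $C$, possibly disconnected. By hypothesis
$t_j\otimes\LL^{j+1}$ and $t_{j+1}\otimes\LL^{j+2}$ are summands of $M(Z)$ and
$M(Z')$, with $Z$ and $Z'$ smooth and projective. By \eqref{hom}, the
corresponding projectors cut out direct summands
\begin{align*}
\Hom(P,P)&\subset\CH^1(C\times C)_\QQ,\\
\Hom(t_j,P)&\subset\CH^1(Z\times C)_\QQ,\\
\Hom(t_{j+1},P)&\subset\CH^2(Z'\times C)_\QQ .
\end{align*}
The homology of $P$ is concentrated in degree $-j$. Hence, by (L2), an element
$\gamma$ of any of these three groups satisfies $\gamma\equiv0$ if and only if
$\H(\gamma)=0$. By (L1), every morphism of Hodge structures $\H(t_j)\to\H(P)$
is of the form $\H(\alpha)$ with $\alpha\in\Hom(t_j,P)$.

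In a semisimple abelian category, a morphism $u\colon P\to Q$ factors through
$v\colon Q'\to Q$ if and only if $av=0$ implies $au=0$ for every
$a\colon Q\to P$. Applied in $\Num$, this shows that (N) is equivalent to
$$\alpha\partial\equiv0\ \Longrightarrow\ \alpha\varphi\equiv0
\qquad\text{for all }\alpha\in\Hom(t_j,P).$$
Applied to polarizable Hodge structures, it shows that (H) is equivalent to
$$\H(\alpha\partial)=0\ \Longrightarrow\ \H(\alpha\varphi)=0
\qquad\text{for all }\alpha\in\Hom(t_j,P).$$
Now $\alpha\partial\in\Hom(t_{j+1},P)$ and $\alpha\varphi\in\Hom(P,P)$, so the
two conditions are the same.

\smallskip
{\em Case} b). Effective Chow motives generate the effective geometric motives
as a triangulated category \cite{Bo2}. So we may assume that each $t_i$ is a
summand of $M(Z_i)^*\otimes\LL$ with $Z_i$ smooth and projective. The motive
$P$ is itself a summand of $M(C)$ for some smooth projective curve $C$. Hence
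$\Hom(P,t_i)$ is a summand of $\CH^1(C\times Z_i)_\QQ$. By (L1) and (L2), its
quotient by $\equiv$ is the group of morphisms of Hodge structures
$\H(P)\to\H(t_i)$. Thus (N) says that $\H(\varphi)$ factors through
$\H(\partial)$. By semisimplicity this is (H).
\end{proof}

\section{Proof of Theorem A${}^\prime$}
Say that $f\colon N\to M$ is a {\em cover} if $N$ is a 1-motive and the image
of $\H_0(f)$ is $\H_0(M)_{(1)}$. We first show that the three motives in the
theorem have covers.

\subsection{Duals of effective motives}
We use the following theorem of Barbieri-Viale and Kahn \cite{BK}; see also
\cite{Vol}. The embedding of ${\rm D}^b(\cM)$ into effective geometric motives
has a left adjoint $\LAlb$. Over $\CC$, the unit $E\to\LAlb(E)$ identifies
$\H_q(\LAlb(E))$ with the largest 1-motivic quotient of $\H_q(E)$, for
every $q$.

The same holds over $k$, because $\LAlb$ commutes with the extension
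$k\subset\CC$. It is enough to check this on smooth projective varieties. There
$\LAlb$ is computed by the connected components, the Albanese variety and the
N\'eron-Severi group.

\begin{lemma}\label{cover1}
If $E$ is effective, then $E^*(1)$ has a cover.
\end{lemma}
\begin{proof}
Dualizing the unit gives a morphism $R\to E^*(1)$, where $R=\LAlb(E)^*(1)$. It
maps $\H_0(R)$ isomorphically onto $\H_0(E^*(1))_{(1)}$. By \ref{tot}, $R$ lies
in ${\rm D}^b(\cM)$ and its cohomology object $N$ of degree $0$ is a direct
summand. We have $\H_0(N)=\H_0(R)$, so $N\to R\to E^*(1)$ is a cover.
\end{proof}

\begin{lemma}\label{eff}
If $\dim U\leq m$, then $M(U)^*(m)$ is effective.
\end{lemma}
\begin{proof}
By the triangles used in Lemma~\ref{div}, $M(U)$ lies in the triangulated
subcategory generated by the motives $M(Z)\otimes\LL^b$ with $Z$ smooth,
projective and connected, $b\geq0$ and $\dim Z+b\leq m$. The dual of such a
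motive is $M(Z)\otimes\LL^{-\dim Z-b}$.
\end{proof}

\subsection{Skeleta}
We need the basic lemma of Beilinson and Nori \cite[\S2.5]{HM}. Let $U$ be an
affine variety of dimension $\leq m$ and let $Z\subset U$ be closed of
dimension $<m$. Then there is a closed subset $U'\supset Z$ of dimension $<m$
with $\H_q(U,U')=0$ for $q\neq m$. Applying this successively for
$m=\dim U,\dots,n+1$ gives:
\begin{itemize}
\item[$(*)$] every closed subset of dimension $\leq n$ of an affine variety $U$
lies in a closed subset $U'$ of dimension $\leq n$ with $\H_q(U,U')=0$ for
$q\leq n$.
\end{itemize}

\begin{proposition}\label{cover2}
The motive $M=M(X,Y)(1-n)[-n]$ has a cover.
\end{proposition}
\begin{proof}
Choose a finite affine open covering of $X$. Form its alternating \v Cech
complex, that of the induced covering of $Y$, and the cone of the map between
them. We obtain a bounded complex $\cdots\to U_1\to U_0$ of affine varieties,
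whose differentials are integral combinations of morphisms defined on connected
components. By Mayer-Vietoris its motive is $M(X,Y)$.

By descending induction on $i$, choose $U_i'\subset U_i$ as in $(*)$,
containing the images of $U'_{i+1}$ under all these morphisms. Then
$U'_\bullet$ is a subcomplex. The cone of $M(U'_\bullet)\to M(X,Y)$ is an
iterated extension of the motives $M(U_i,U_i')[i]$ with $i\geq0$, so its
homology vanishes in degrees $\leq n$. Hence
$\H_n(M(U'_\bullet))\to\H_n(X,Y)$ is surjective.

The motive $E=M(U'_\bullet)^*(n)[n]$ is effective by Lemma~\ref{eff}. We have
obtained a morphism
$$h\colon E^*(1)=M(U'_\bullet)(1-n)[-n]\longrightarrow M$$
with $\H_0(h)$ surjective. The Hodge types $(a,b)$ of $\H_0(E^*(1))$ satisfy
$a,b\geq-1$, and therefore so do those of $\H_0(M)$.

Let $H$ be any graded-polarizable mixed Hodge structure with such types. Then
$W_{-1}H$ is 1-motivic, so $H_{(1)}$ is the inverse image in $W_0H$ of the
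space of Hodge classes of $\Gr_0^WH$. Since polarizable Hodge structures are
semisimple, $H\mapsto H_{(1)}$ is exact on these structures. Thus $\H_0(h)$
maps $\H_0(E^*(1))_{(1)}$ onto $\H_0(M)_{(1)}$. The composite of $h$ with a
cover of $E^*(1)$, given by Lemma~\ref{cover1}, is a cover of $M$.
\end{proof}

\subsection{End of the proof}\label{end}
Let $M$ be one of the three motives of the theorem. The first one is of the
form $E^*(1)$ with $E$ effective, and so is the third by Lemma~\ref{eff}. They
satisfy condition b) of Proposition~\ref{key} and have covers by
Lemma~\ref{cover1}. The second one satisfies condition a) by Lemma~\ref{div}
and has a cover by Proposition~\ref{cover2}.

Let $f\colon N\to M$ be any morphism from a 1-motive. The kernel of $\H_0(f)$
is a mixed Hodge substructure of $\TT(N)$. By Deligne's equivalence
\cite[10.1.3]{De} it is $\TT(K)$ for a subobject $K$ of $N_\CC$. Such a
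subobject is given by a sublattice and a semi-abelian subvariety. It is
therefore defined over the algebraically closed field $k$.

Proposition~\ref{key} applied to $f|_K$ gives $K\subset K_f$. Applied to
$f|_{K_f}$ it gives $K_f\subset K$. Hence $f$ induces an injection
$$\TT(N/K_f)\hookrightarrow\H_0(M)_{(1)}.$$
These injections are compatible with the transition maps and with morphisms in
the variable $M$. When $f$ is a cover the injection is bijective. So the system
defining $\Picn(M)$ is constant from any cover on, and $\Picn(M)=N/K_f$ for
every cover $f$. This proves Theorem~A${}^\prime$.\hfill$\Box$

\subsection{Proof of the Corollary}
Let $f\colon N\to M$ be a cover. By the comparison isomorphisms and \ref{end},
the kernel of the $\ell$-adic or De Rham realization of $f$ is the
corresponding realization of $K_f$. So $f$ induces injections from the
$\ell$-adic and De Rham realizations of $\Picn(M)$ into those of $M$ in degree
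$0$. They are independent of $f$, because the index set is directed. They are
induced by a morphism of motives over $k$, so they are algebraically defined
and compatible with the comparison isomorphisms.

Take $M=M(X,Y)(1-n)[-n]$ and let $Q$ be the Cartier dual of $\Picn(M)$.
Applying $\Hom(-,\QQ(1))$ to Theorem~A${}^\prime$ shows that $\TT(Q)$ is the
largest 1-motivic quotient of $\H^n(X,Y;\QQ(n))$. In the same way we get
algebraically defined surjections from the $\ell$-adic and De Rham cohomology
onto the realizations of $Q$.

Following \cite{Ra}, let $\Lambda_\ell$ be the image of
$\H^n_{\et}(X,Y;\ZZ_\ell(n))$ in the $\ell$-adic realization of $Q$. By Artin's
comparison theorem $\Lambda_\ell=\Lambda\otimes\ZZ_\ell$, where
$\Lambda\subset\TT(Q)$ is the image of $\H^n(X,Y;\ZZ(n))$. Note that
$\Lambda={\rm II}_n(\H^n(X,Y))$. Lattices in $\TT(Q)$ correspond bijectively to
1-motives over $k$ equipped with an isomorphism to $Q$ in $\cM$. Hence exactly
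one such 1-motive has $\ell$-adic lattice $\Lambda_\ell$ for all $\ell$. This
algebraic condition defines ${\bf II}^n(X,Y)$, and its Hodge realization is
$\Lambda$. Every step is functorial in $(X,Y)$.

Suppose that $(X,Y)$ is defined over $k_0$ and that $k=\bar k_0$. The
definition does not use the embedding in $\CC$, so transport of structure gives
a Galois descent datum on ${\bf II}^n(X,Y)$. This datum is continuous, since a
cover $f$ and the subobject $K_f$ are defined over a finite extension of $k_0$.
It is effective, since semi-abelian varieties are quasi-projective.

The case ${\rm II}_d$ is identical, with the twist $d$ in place of $n$. In
case I one does not dualize, and $\Lambda_\ell$ is the inverse image of
$\H^n_{\et}(X,Y;\ZZ_\ell(1))/{\rm torsion}$.\hfill$\Box$

\section{The integral weight filtration}
Here $k=\CC$. Let $W$ be the integral weight filtration of Gillet and Soul\'e
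\cite{GS}. Let $\H^j_{(1)}\subset\H^j(X,Y;\ZZ)$ be the largest substructure
with types in $\{0,1\}^2$. By \cite[Thm.~0.1]{BRS}, the free part of the
1-motive constructed there realizes the image of $W_2\H^j_{(1)}$ in
$\H^j_{(1)}/{\rm torsion}$. This image is everything for $j\leq2$
\cite[Thm.~0.2]{BRS}. We show that it can be smaller for $j=3$.

\subsection{A product of Enriques surfaces}
Let $S$ be an Enriques surface. Let $\tilde S\to S$ be its K3 cover, with
involution $\sigma$ and class $a\in\H^1(S,\ZZ/2)$. Choose a smooth ample curve
$\tilde C\subset\tilde S$ with $\sigma\tilde C\neq\tilde C$, and let
$C\subset S$ be its image. Put $X=S\times S$ and $Y=C\times C$.

\begin{proposition}
There is a class $x\in\H^3(X,Y;\ZZ)$ which is rationally of weight $0$ and does
not lie in $W_2\H^3(X,Y;\ZZ)+{\rm torsion}$.
\end{proposition}
\begin{proof}
The inverse image $\tilde C\cup\sigma\tilde C$ of $C$ is connected, so
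$a|_C\neq0$. The map $\tilde C\to C$ is the normalization, and $a$ vanishes on
$\tilde C$. Up to homotopy, $C$ is a wedge of $\tilde C$ and some circles.
Hence $a|_C$ is the reduction of a class $b\in\H^1(C,\ZZ)$ which vanishes on
$\tilde C$. Such a class has weight $0$.

Let $\delta\colon\H^2(Y)\to\H^3(X,Y)$ be the coboundary. Modulo $2$ the class
$b\times b$ is the restriction of $a\times a$. So $\delta(b\times b)=2x$ for
some integral class $x$, which is rationally of weight $0$.

As $X$ is smooth and projective, $W_2\H^3(X,\ZZ)=0$. Therefore
$W_2\H^3(X,Y;\ZZ)\subset\im\delta$. Suppose that $x-\delta(c)$ is torsion for
some $c\in\H^2(Y,\ZZ)$. Then a nonzero multiple of $b\times b-2c$ comes from
$X$. Since $b_1(S)=0$, its K\"unneth component in the free group
$\H^1(C,\ZZ)^{\otimes2}$ is zero. Thus $b\otimes b$ is divisible by $2$, which
contradicts $a|_C\neq0$.
\end{proof}

\section{Proof of Theorem B${}^\prime$}
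Now $k$ has characteristic $p>0$. Put $\WW=\WW(k)$ and $K=\WW[1/p]$, and write
${\cal C}$ for the Cartier operator.

\subsection{A surface and a curve}
The example rests on closed 1-forms that are not indefinitely closed. Their
role in $\H^1_\DR$ was found by Oda \cite{Oda}, and their relation to torsion
in $\H^2_\crys$ is studied in \cite[II.6]{Il}.

Mumford \cite{Mu} proved that every rational 1-form on a smooth projective
surface becomes regular on a suitable smooth projective surface mapping onto it
separably. Apply this to the form $x^py^{p-1}dy$ on ${\bf P}^2$. We get a
surface $X$ with a regular closed form $\eta$ such that ${\cal C}\eta=x\,dy$.
By separability $dx\wedge dy\neq0$ on $X$, so the regular form ${\cal C}\eta$
is {\em not} closed.

Choose a smooth connected ample curve $Y\subset X$ with
$$\H^1(X,\cO_X(-Y))=0,\qquad\H^0(X,\Omega^1_X(-Y))=0.$$
A general member of a high multiple of an ample class will do. We also have
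$\H^0(Y,\cO_Y(-Y))=0$ for reasons of degree. Hence the restriction maps
\begin{equation}\label{inj}
\H^1(X,\cO_X)\to\H^1(Y,\cO_Y),\qquad
\H^0(X,\Omega^1_X)\to\H^0(Y,\Omega^1_Y)
\end{equation}
are injective. It follows that $\H^1_\DR(X)\to\H^1_\DR(Y)$ is injective, and
so $\H^1_\DR(X,Y)=0$.

\subsection{Proof of 1)}
The crystalline cohomology of the pair is that of the fiber of
$R\Gamma_\crys(X/\WW)\to R\Gamma_\crys(Y/\WW)$. The derived reduction of this
complex modulo $p$ computes $\H^*_\DR(X,Y)$. Hence
$H=\H^2_\crys((X,Y)/\WW)$ is free, and $H/pH$ embeds in $\H^2_\DR(X,Y)$.

Let $\delta\colon\H^1_\crys(Y/\WW)\to H$ be the coboundary. Its image spans
$W_1(H\otimes\QQ)$. Put $\Lambda=H\cap W_1(H\otimes\QQ)$. For
$e\in\H^1_\crys(Y/\WW)$ with reduction $\bar e\in\H^1_\DR(Y)$, we have
\begin{equation}\label{crit}
\delta(e)\in pH\quad\Longleftrightarrow\quad
\bar e\text{ comes from }\H^1_\DR(X).
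\end{equation}

Choose $e$ with $\bar e=\eta|_Y$. By \eqref{crit}, $\lambda=\delta(e)/p$ lies
in $\Lambda$. Suppose that $V\lambda\in\Lambda$, so that $\delta(Ve)\in pH$. On
$\H^0(Y,\Omega^1_Y)$ the reduction of $V$ is ${\cal C}$ \cite[\S5]{Oda}. By
\eqref{crit}, the form $({\cal C}\eta)|_Y$ is then the restriction of a class
$\xi\in\H^1_\DR(X)$.

The first injection in \eqref{inj} shows that $\xi$ maps to zero in
$\H^1(X,\cO_X)$. So $\xi$ is a closed global 1-form. The second injection then
gives $\xi={\cal C}\eta$, which is not closed. This contradiction shows that
$V\lambda\notin\Lambda$. The crystalline realization of a 1-motive is a
Dieudonn\'e module \cite[\S1.3]{AB}, so it cannot be isomorphic to
$\Lambda$.\hfill$\Box$

\subsection{Proof of 2)}
Let $z$ be a numerically trivial one-cycle on $X$. Let $Y$ be its support, with
irreducible components $Y_1,\dots,Y_m$. Taking degrees on the $Y_i$ gives maps
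$$\rho\colon\NS(X)\otimes K\to K^m,\qquad
\rho'\colon\H^2_\crys(X/\WW)\otimes K\to K^m,$$
with $\im\rho\subset\im\rho'$.

For this pair the construction of \cite{BRS} gives, up to isogeny,
$$\Pic^+(X,Y;2)=[\Coker(\NS(X)\to\ZZ^m)\to0].$$
On the other hand $W_2(\H^3_\crys((X,Y)/\WW)\otimes K)=\Coker\rho'$, and this
space is spanned by the classes of the discrete part. Conjecture~C up to
isogeny therefore says that $\Coker\rho$ and $\Coker\rho'$ are isomorphic.
Comparing dimensions gives $\im\rho=\im\rho'$.

The linear form on $K^m$ defined by $z$ vanishes on $\im\rho$, hence on
$\im\rho'$. Thus $z$ is orthogonal to $\H^2_\crys(X/\WW)\otimes K$, and its
class is zero by Poincar\'e duality.\hfill$\Box$

\end{document}
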